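\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{ex}[lem]{Example}
\newtheorem{question}[lem]{Question}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\q}{\mathfrak{q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\mld}{mld}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Ht}{ht}
\DeclareMathOperator{\spec}{Spec}
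\DeclareMathOperator{\proj}{Proj}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{center}
\Large INTERSECTIONS AND MINIMAL LOG DISCREPANCIES%
\footnotetext{2020 Mathematics Subject Classification 14B05, 14E18, 14E30, 13H15}

\bigskip
\normalsize\textsc{Abstract}
\end{center}

\footnotesize Let $(X,\Delta)$ be a complex log canonical pair with $X$ of klt type. If $W$ is an irreducible component of the intersection of subvarieties $Y$ and $Z$, we prove that $\mld(W)\leq\mld(Y)+\mld(Z)$. This extends Serre's Intersection Theorem, and Sather-Wagstaff's theorem on intersections of symbolic powers, to klt singularities. It also removes from a theorem of Koll\'ar, in the klt case, the restriction that the sum be less than one. The proof makes two marked points on an arc collide. An example shows that the inequality fails for general log canonical singularities.

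\normalsize
\section{Introduction}\label{sec:intro}

Let $X$ be a normal complex variety, and let $Y$ and $Z$ be subvarieties having $o$ as an isolated common point. When $X$ is smooth at $o$, two facts are available. The first is the intersection theorem, $\codim Y+\codim Z\geq\dim X$. The second is due to Sather-Wagstaff~\cite{SW} and concerns the case of equality: a function that vanishes to order $m$ along $Y$ and to order $n$ along $Z$ vanishes to order at least $m+n$ at $o$. On a singular variety even the first fact is false, and one would like to know what should replace $\dim X$.

\begin{ex}\label{ex:quadric}
On the threefold $X=V(x_1x_2-x_3x_4)\subset\A^4$, the planes $Y=V(x_1,x_3)$ and $Z=V(x_2,x_4)$ meet only at the origin. Their codimensions add up to $2$. This number is visible in the singularity: it is the log discrepancy of the divisor obtained by blowing up the origin.
\end{ex}

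We recall the invariant that appears here. A \emph{pair} $(X,\Delta)$ consists of a normal variety and an effective $\R$-divisor such that $K_X+\Delta$ is $\R$-Cartier. A prime divisor $E$ on a resolution $\rho\colon\wt X\to X$ has \emph{log discrepancy}
\[ A_\Delta(E)=1+\ord_E\bigl(K_{\wt X}-\rho^*(K_X+\Delta)\bigr). \]
The pair is \emph{log canonical} if all log discrepancies are nonnegative, and \emph{klt} if all are positive. We say that $X$ is \emph{of klt type} if it locally carries a $\Q$-divisor $B$ with $(X,B)$ klt. Subvarieties are irreducible, closed and different from $X$. For a subvariety $W$ of a log canonical pair, the \emph{minimal log discrepancy} $\mld(W)$ is the least value of $A_\Delta(E)$ among divisors $E$ with center $W$.

\begin{ex}\label{ex:smooth}
Let $X$ be smooth, let $f$ be a nonzero function, and let $\Delta=\varepsilon\dv(f)$. For a fixed $W$ and small $\varepsilon>0$ we have $\mld(W)=\codim W-\varepsilon\ord_Wf$. The inequality $\mld(o)\leq\mld(Y)+\mld(Z)$ then reads
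\[ \dim X-\varepsilon\ord_of\leq\codim Y+\codim Z-\varepsilon(m+n). \]
Its constant term is the intersection theorem. When the constant terms agree, its linear term is Sather-Wagstaff's theorem.
\end{ex}

Thus the two facts are parts of one inequality, and that inequality makes sense on singular varieties.

\begin{question}\label{q:main}
If $W$ is an irreducible component of $Y\cap Z$, is $\mld(W)\leq\mld(Y)+\mld(Z)$?
\end{question}

The question has roots in commutative algebra and in birational geometry. Serre~\cite{serre} proved the intersection theorem for all regular local rings. The statement on orders of vanishing, $\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$, originates for $n=1$ in the work of Kurano and Roberts~\cite{KR} on intersection multiplicities. Sather-Wagstaff proved it for regular rings containing a field, by extending Serre's theorem to nonregular rings under a hypothesis on Hilbert--Samuel multiplicities. Peskine and Szpiro had proposed a different extension, to modules of finite projective dimension, which Ma~\cite{ma} has disproved.

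On the birational side, Kawamata and Ambro showed that an intersection of log canonical centers is a union of log canonical centers. This is the case $\mld(Y)=\mld(Z)=0$. The closest earlier result is the following theorem of Koll\'ar~\cite[Theorem 2]{kollar:centers}.

\begin{thm}\label{thm:kollar}
Question~\ref{q:main} has an affirmative answer for a log canonical pair when $\mld(Y)+\mld(Z)<1$.
\end{thm}

Koll\'ar's proof extracts the two divisors on a crepant model with effective boundary. This is impossible for divisors of log discrepancy greater than one, so the method does not reach Example~\ref{ex:smooth}. The case in which $Z$ is a divisor is already deep. It implies Shokurov's bound $\mld(W)\leq\codim W$ and Ambro's semicontinuity conjecture~\cite{ambro}, which were proved only recently, by Landi~\cite{landi}. Our main result answers the question on varieties of klt type, with no numerical restriction.

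\bigskip
\noindent\textbf{Theorem~\ref{thm:sub}}
\textit{Let $(X,\Delta)$ be a log canonical pair over $\C$ with $X$ of klt type. If $W$ is an irreducible component of the intersection of subvarieties $Y$ and $Z$, then $\mld(W)\leq\mld(Y)+\mld(Z)$.}

\bigskip
In particular $\codim Y+\codim Z\geq\mld(W)$, which is Serre's theorem for klt singularities. Corollary~\ref{cor:powers} gives the matching statement for symbolic powers. Applied to cones, the theorem shows that two subvarieties of a Fano manifold must meet if their codimensions add up to less than the index. All of this follows from a way of adding two divisorial valuations.

\bigskip
\noindent\textbf{Theorem~\ref{thm:add}}
\textit{Let $(X,\Delta)$ be a pair over $\C$ with $X$ of klt type, and let $E_1,E_2$ be divisors over $X$ whose centers $Y,Z$ have a common point. Given finitely many nonzero regular functions $f$ on $X$, there are a divisor $E$ with center contained in $Y\cap Z$ and an integer $c\geq1$ such that}
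\[ cA_\Delta(E)\leq A_\Delta(E_1)+A_\Delta(E_2)\quad\textit{and}\quad c\ord_Ef\geq\ord_{E_1}f+\ord_{E_2}f \]
\textit{for each of the given functions.}

\bigskip

The point is that $c$ is an integer. For log canonical thresholds, which do not detect the scaling of a valuation, a related inequality was proved by C.~Xu and Zhuang~\cite{XZ}.

To prove the theorem we read log discrepancies as codimensions in arc spaces, following~\cite{EMY,ELM}. Consider discs in $X$ that meet $E_1$ at one point and $E_2$ at another. Collision of the two points is a single equation, so Krull's principal ideal theorem bounds the codimension of the limiting arcs. The collision construction is modeled on the factorization structures of Beilinson--Drinfeld and Kapranov--Vasserot~\cite{KV}. On affine space this is the whole proof; see Proposition~\ref{prop:affine}.

On a singular variety the difficulty is to produce even one such collision without further passages through the singular locus. For this we use Z.~Xu's recent theorem~\cite{zxu} that klt Fano varieties have free rational curves in their smooth loci. Proposition~\ref{prop:descent} is a local counterpart of his descent of free curves along a minimal model program. We also use the combs of Koll\'ar, Miyaoka and Mori~\cite{kollar:book}, and the deformation to the cone over a Koll\'ar component studied by Li and C.~Xu~\cite{LX}.

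We close with the hypotheses. Log canonicity alone is not enough: Example~\ref{ex:lc} is a log canonical sixfold with $\mld(Y),\mld(Z)\leq 3/2$ and $\mld(W)\geq7/2$. Hence some restriction is necessary in Theorem~\ref{thm:kollar}. Since semicontinuity does hold for such varieties, Theorem~\ref{thm:sub} is not a formal consequence of it. Our proof needs characteristic zero, and it says nothing about the mixed characteristic conjectures in~\cite{SW}.

\section{The Main Results}\label{sec:main}

We work over $\C$ and use the terminology of~\cite{KM}. An open subset is \emph{big} if its complement has codimension at least two. A projective variety is of \emph{Fano type} if it carries a $\Q$-divisor $\Theta$ making it klt with $-(K+\Theta)$ ample. The following results will be used.

\begin{enumerate}
\item Let $g$ be a generically finite morphism from a smooth $d$-fold to $\A^d$, and let its Jacobian have order $j$ along an arc $\gamma$. Let $l>2j$. Every arc congruent to $g(\gamma)$ modulo $t^l$ equals $g(\gamma')$ for some $\gamma'\equiv\gamma$ modulo $t^{l-j}$. The jets modulo $t^l$ that agree with $\gamma$ modulo $t^{l-j}$ and map to the jet of $g(\gamma)$ form an affine space of dimension $j$.

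\item Let $(M,B)$ be klt. On a log resolution, let $\Theta$ be the strict transform of $B$ plus the reduced exceptional divisor. A $(K+\Theta)$-minimal model program with scaling over $M$ terminates and contracts exactly the exceptional divisors. All its models are $\Q$-factorial and dlt.

\item A closed point $o$ of a klt pair $(X,B)$ has a \emph{Koll\'ar component}. This is a projective birational morphism $X'\to X$, an isomorphism away from $o$, whose fiber over $o$ is a prime divisor $E_0$, such that $-E_0$ is relatively ample and $(X',E_0+B')$ is plt. Here $B'$ is the strict transform.

\item The smooth locus of a klt Fano variety of positive dimension contains a very free rational curve.

\item Any morphism from a finite subscheme of $\PP^1$ to a smooth projective rationally connected variety extends to $\PP^1$.

\item Let $S$ be proper over a Noetherian ring that is complete for the $s$-adic topology. A compatible system of morphisms from the subschemes $\{s^n=0\}$ to a separated Deligne--Mumford stack of finite type comes from a morphism on $S$.
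\end{enumerate}

Property 1 is Hensel's lemma, as in~\cite[Lemma 3.4]{DL}. Property 2 is~\cite[Theorem 1.8]{birkar}, and property 3 is~\cite[Lemma 1]{cxu}. Property 4 is~\cite[Theorem 1.1]{zxu}, combined with the passage from free to very free curves in~\cite[Section 5]{JLR}. Property 5 is a case of weak approximation~\cite{HT}, and property 6 follows from~\cite{HR}.

\medskip
We first set up coordinates in which arcs can be counted. Let $V$ be a normal affine variety of dimension $d$. Fix finitely many effective divisors $\Delta$ with $K_V+\Delta\sim_\R0$, and a finite set $\cF$ of nonzero regular functions. Choose a finite surjection $x=(x_1,\dots,x_d)\colon V\to\A^d$ and a regular function $z$ generating $\C(V)$ over $\C(x)$. Then $V$ is the normalization of a hypersurface $P(x,z)=0$ in $\A^{d+1}$. Enlarge $\cF$ so that each divisor $\dv(dx_1\wedge\dots\wedge dx_d)+\Delta$ is an $\R$-linear combination of divisors of members of $\cF$.

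Next choose a polynomial $h(x,z)$, nonzero on $V$ and divisible by $P_z=\partial P/\partial z$, such that every member of $\cF$ is a quotient of two polynomials dividing $h$. We may assume that $h$ vanishes on any given proper closed subset, and in particular on the divisors $\Delta$. Take a resolution $\wt V\to V$ that is an isomorphism where $h\neq0$, and on which $\{h=0\}$ is a simple normal crossing divisor $D=\sum D_i$. Write $\dv(dx_1\wedge\dots\wedge dx_d)=\sum k_iD_i$ on $\wt V$.

An \emph{arc of $V$} is a morphism $\gamma\colon\spec K[\![t]\!]\to V$ with $h(\gamma)\neq0$, where $K\supseteq\C$ is algebraically closed. We identify it with its lift to $\wt V$ and with its image in $\A^{d+1}$. Its \emph{contact vector} $m=(m_i)$ records its orders along the $D_i$. This vector determines $\ord f(\gamma)$ for $f\in\cF$, as well as
\[ e(\gamma)=\ord h(\gamma),\qquad \kappa(\gamma)=\sum m_i(k_i+1),\qquad A_\Delta(\gamma)=\sum m_iA_\Delta(D_i). \]
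We use the same notation with $m$ in place of $\gamma$. By the choice of $\cF$, there are real constants $a_f$, depending on $\Delta$, such that
\begin{equation}\label{eq:A}
A_\Delta(\gamma)=\kappa(\gamma)-\sum_{f\in\cF}a_f\ord f(\gamma).
\end{equation}
For $m\neq0$, let $T(m)$ be the set of arcs of $\A^{d+1}$ of the form $\gamma+(0,\dots,0,t^{2e(m)}\psi)$, where $\gamma$ has contact vector $m$ and $\psi$ is any power series. Recall that a \emph{cylinder} is the inverse image of a constructible set of jets.

\begin{lem}\label{lem:codim}
If $T(m)$ is nonempty, it is a cylinder of codimension $\kappa(m)+2e(m)$.
\end{lem}

\begin{proof}
The arcs of $\wt V$ with contact vector $m$ form a cylinder $C$ of pure codimension $\sum m_i$. The Jacobian of $x$ has order $j=\sum m_ik_i$ on $C$. For large $l$, the arc $\gamma'$ of property 1 again lies in $C$, and $z(\gamma')\equiv z(\gamma)$ modulo $t^{2e(m)}$. Hence $x(C)$ and $T(m)$ are cylinders.

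An arc of $\A^d$ has only finitely many preimages in $C$. So the fibers of $C\to x(C)$ on jets are finite unions of affine spaces of dimension $j$, and $x(C)$ has codimension $\sum m_i+j=\kappa(m)$. For the same reason, $x$ determines $z$ modulo $t^{2e(m)}$ up to finitely many choices. This imposes $2e(m)$ further conditions.
\end{proof}

Let $Z_1,\dots,Z_r$ be irreducible closed cylinders of arcs in $\A^{d+1}$, with $Z_j$ defined modulo $t^{l_j}$. Over $\A^r$, with coordinates $t_1,\dots,t_r$, consider the vector bundle with fiber
\[ \Bigl(\C[t]\big/\prod_j(t-t_j)^{l_j}\Bigr)^{d+1}. \]
Let $\cZ$ be the closure of the locus where the $t_j$ are distinct and $\varphi(t_j+t)\in Z_j$ for every $j$. Its fiber over the origin defines a closed cylinder $Z_1*\dots*Z_r$, the \emph{fusion} of the $Z_j$. Increasing the $l_j$ only pulls $\cZ$ back along a surjection of bundles, so we take the $l_j$ as large as needed.

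By the Chinese Remainder Theorem, $\cZ$ is irreducible of codimension $\sum\codim Z_j$. Where the points indexed by a subset $I$ are different from the remaining points, $\cZ$ is the product of the analogous varieties $\cZ_I$ and $\cZ_{I^c}$. Also $\cZ$ is stable under translations and scalings of $t$. We therefore have the following criterion.
\begin{quote}
$(*)$ A point lies in $\cZ$ if and only if, for each cluster of equal $t_j$, the expansion of $\varphi$ there lies in the fusion of the corresponding $Z_j$.
\end{quote}

\begin{defn}
A \emph{type} $\tau=nD_i$ is a contact vector whose only nonzero entry is $m_i=n$. Let $Z(\tau)$ be the closure of $T(\tau)$; it is irreducible. An arc $\gamma$ of $V$ \emph{splits into} the list of types $\tau_1,\dots,\tau_r$ if
\[ \gamma\in Z(\tau_1)*\dots*Z(\tau_r)\quad\text{and}\quad e(\gamma)=\sum e(\tau_j). \]
A type is \emph{harmless} if $n=1$ and $D_i$ is not exceptional over $V$.
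\end{defn}

An arc of type $\tau$ splits into $\tau$, and an arc with $e(\gamma)=0$ splits into the empty list. Harmless types have $A_\Delta\leq1$, because $\Delta$ is effective.

A \emph{wedge} is a morphism $\sigma\colon\spec K[\![s,t]\!]\to V$ with $h(\sigma(0,t))\neq0$. We call $\sigma(0,t)$ its \emph{central arc}. After extracting a root of $s$, Weierstrass preparation writes $h(\sigma)$ as a unit times $\prod(t-t_j)^{e_j}$ with distinct $t_j\in sK[\![s]\!]$. The arcs $\sigma(s,t_j+t)$, taken over an algebraic closure of $K(\!(s)\!)$, are the \emph{hits} of $\sigma$.

\begin{lem}\label{lem:formal}
\textup{(a)} If $\gamma$ splits into a list, then so do the arcs $\gamma(ct)$ for $c\neq0$, and all arcs congruent to $\gamma$ modulo a sufficiently high power of $t$.

\textup{(b)} If the generic arc of type $\tau$ splits into a list $\mathbf t$, then every arc of type $\tau$ does. Moreover, $\tau$ may then be replaced by $\mathbf t$ in any splitting.

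\textup{(c)} If each hit of a wedge splits into some list, then the central arc splits into the concatenation of these lists.
\end{lem}

\begin{proof}
Part (a) holds because a fusion is a cylinder stable under scaling.

For any list, $\cZ$ is stable under adding multiples of $\prod(t-t_j)^{2e(\tau_j)}$ to $z$. Hence
\begin{equation}\label{eq:stable}
Z(\tau_1)*\dots*Z(\tau_r)\text{ is stable under adding multiples of }t^{2\sum e(\tau_j)}\text{ to }z.
\end{equation}
In (b), the fusion of $\mathbf t$ is closed, so it contains all arcs of type $\tau$. By \eqref{eq:stable} it contains $Z(\tau)$. By $(*)$, the variety $\cZ$ of a list containing $\tau$ then maps into that of the refined list, on placing all members of $\mathbf t$ at the position of $\tau$. Taking fibers over the origin proves (b).

In (c), place the list of the $j$th hit at $t_j$. Weierstrass division turns $\sigma$ into a $K[\![s]\!]$-point of the bundle. Its generic point lies in $\cZ$ by $(*)$, and therefore so does its closed point. Finally, $e(\sigma(0,t))=\sum e_j$.
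\end{proof}

The next lemma is the source of all our inequalities.

\begin{lem}\label{lem:krull}
Suppose that some arc splits into $\tau_1,\dots,\tau_r$, where $r\geq2$. Then there are a set of indices $I\supseteq\{1,2\}$ and an arc $\beta$ over $\C$ that splits into $(\tau_j)_{j\in I}$, such that
\[ \ord f(\beta)=\sum_{j\in I}\ord f(\tau_j)\qquad(f\in\cF) \]
and, for each of the fixed divisors $\Delta$,
\[ A_\Delta(\beta)\leq A_\Delta(\tau_1)+A_\Delta(\tau_2)+\sum_{j\in I\smallsetminus\{1,2\}}\bigl(A_\Delta(\tau_j)-1\bigr). \]
\end{lem}

\begin{proof}
Put $e_j=e(\tau_j)$ and $e_j'=\ord P_z(\tau_j)\leq e_j$. If a polynomial $g$ has order at least $a_j$ on $Z(\tau_j)$ for all $j$, then $g(\varphi)$ is divisible by $\prod(t-t_j)^{a_j}$ on all of $\cZ$, since this is a closed condition. We may take $a_j=\ord g(\tau_j)$ when $g$ divides $h$. By Taylor's formula we may take $a_j=2e_j+e'_j$ when $g=P$.

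Let $\cZ^\circ\subseteq\cZ$ be the open set on which $h(\varphi)/\prod(t-t_j)^{e_j}$ vanishes at no $t_j$. By hypothesis it has a point over the origin. So the equation $t_1=t_2$ cuts out a nonempty divisor on $\cZ^\circ$. Choose a component, and let $I$ be the set of $j$ such that $t_j=t_1$ on it.

Generically this component is the product of $\cZ_{I^c}$ with a divisor in $\cZ_I$. That divisor lies over the small diagonal and is stable under translation. It is therefore $\A^1\times C$, where $C$ is an irreducible cylinder in the fusion of $(\tau_j)_{j\in I}$. Put $e=\sum_Ie_j$ and $e'=\sum_Ie_j'$. Comparing dimensions and using Lemma~\ref{lem:codim}, we find
\[ \codim C=\sum_{j\in I}\kappa(\tau_j)+2e-|I|+2. \]

A general $\varphi\in C$ has $\ord h(\varphi)=e$. If $h=gg'$, the lower bounds for the orders of $g$ and $g'$ add up to $e$, so both are equalities. In particular $\ord P_z(\varphi)=e'$, while $\ord P(\varphi)\geq2e+e'>2e'$. By Hensel's lemma, changing $z$ by a multiple of $t^{2e}$ moves $\varphi$ onto the hypersurface. This gives an arc $\beta$ of $V$. It splits into $(\tau_j)_{j\in I}$ by \eqref{eq:stable}, and it has the stated orders on $\cF$.

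Only finitely many contact vectors have $e(m)=e$. Thus for one of them $T(m)$ contains a dense subset of $C$, and we choose $\beta$ with this contact vector. Then
\[ \kappa(\beta)+2e=\codim T(m)\leq\codim C. \]
Now apply \eqref{eq:A}.
\end{proof}

It remains to construct splittings. We begin with arcs in a smooth orbifold.

\begin{lem}\label{lem:general}
Let $\cX$ be a smooth Deligne--Mumford stack with a birational morphism to $V$. Suppose that every divisor of $\cX$ on which $h$ vanishes corresponds to some $D_i$, and has generic stabilizer of order $n_i$. Then an arc of $V$ that lifts to $\cX$ is the central arc of a wedge in $\cX$ all of whose hits have types $n_iD_i$, with $D_i$ a divisor of $\cX$.
\end{lem}

\begin{proof}
In \'etale coordinates at $\gamma(0)$, consider $\gamma(t)+w$ over $K[\![t,w_1,\dots,w_d]\!]$. This is a regular morphism to the chart. So the reduced divisor $\{h=0\}$ pulls back to a reduced divisor, which is defined by a Weierstrass polynomial in $t$ with nonzero discriminant.

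Outside a subset of codimension two contained in $\{h=0\}$, the stack is locally the root stack of $\wt V$ along a single $D_i$. The inverse image of this subset is finite over $K[\![w]\!]$, and its image lies in a hypersurface. Substitute $w=sc$ for a general $c\in K^d$. The hits are then transverse to $\{h=0\}$ in $\cX$ and avoid the subset, as required.
\end{proof}

The second part of the next lemma is an orbifold form of property 4. For smooth orbifolds, compare Lehmann and Tanimoto~\cite{LT}.

\begin{lem}\label{lem:curves}
Let $G$ be a variety of Fano type and positive dimension, and let $G^\circ$ be a big open subset of its smooth locus.

\textup{(a)} $G^\circ$ contains a very free rational curve.

\textup{(b)} Suppose that $(G,\Theta)$ is klt, that $-(K_G+\Theta)$ is ample, and that $\Theta\geq\Theta_0=\sum(1-1/m_l)G_l$ for distinct prime divisors $G_l$ and positive integers $m_l$. Then through a general point there passes a nonconstant map $\PP^1\to G^\circ$ under which each $G_l$ pulls back to a divisor divisible by $m_l$.
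\end{lem}

\begin{proof}
After a small modification, and after increasing $\Theta$, we may assume that $G$ is $\Q$-factorial. Since $G$ is a Mori dream space~\cite{BCHM}, the big divisor $-K_G$ has an ample model $G'$. It is a klt Fano variety, and $G\dashrightarrow G'$ is a birational contraction. Hence a big open subset of $G'$ is isomorphic to an open subset of $G^\circ$. The curve from property 4 can be moved into this subset by~\cite[II.3.7]{kollar:book}. This proves (a).

For (b), put $L=\sum G_l/m_l$ and form the Seifert $\PP^1$-bundle
\[ \pi\colon M=\proj_G\bigoplus_{n\geq0}\ \bigoplus_{0\leq i\leq n}\cO_G(\lfloor iL\rfloor)\longrightarrow G, \]
with its two sections $S_0$ and $S_\infty$. It is equidimensional. Near a general point of $G_l=\{y=0\}$ and away from the sections, it has coordinates $u,w$ with $w$ invertible and $y=u^{m_l}/w$. So $\pi^*G_l$ is divisible by $m_l$, and
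\[ K_M+S_0+S_\infty+\pi^*(\Theta-\Theta_0)=\pi^*(K_G+\Theta). \]
Lower the coefficients of $S_0$ and $S_\infty$ slightly. The log canonical divisor becomes anti-ample, because $S_0+S_\infty$ is $\pi$-ample. The pair also becomes klt. Indeed, by~\cite[5.20]{KM} this can be checked after a finite cover of $G$ on which $L$ is Cartier, and there we have an ordinary $\PP^1$-bundle. Thus $M$ is of Fano type. Apply (a) to the smooth locus of $\pi^{-1}(G^\circ)$, and project a general deformation of the curve to $G$.
\end{proof}

We now show that a suitable multiple of any exceptional type can be split into nonexceptional ones.

\begin{prop}\label{prop:descent}
Let $V'\to V$ be a projective birational morphism dominated by $\wt V$, and let $(V',B')$ be klt with $B'$ supported in $\{h=0\}$. For each $D_i$ that is a divisor on $V'$, fix an integer $n_i\geq1$ such that its coefficient in $B'$ is at least $1-1/n_i$. Then there are integers $n_i\geq1$ for the other components with the following property. For each $i$, all arcs of type $n_iD_i$ split into one list $\mathbf t_i$ of types $n_jD_j$, where the $D_j$ are divisors on $V'$.

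If $H$ is an effective $\Q$-Cartier divisor on $V'$ supported in $\{h=0\}$ and $\ord_{D_i}H>0$, then $\mathbf t_i$ involves a component of $H$.
\end{prop}

\begin{proof}
For a divisor on $V'$, take $\mathbf t_i=(n_iD_i)$. Run the program of property 2 from $\wt V$ over $V'$. We treat the exceptional divisors in the reverse of the order in which they are contracted. Suppose that $E$ is contracted by a step starting from the model $M$, and that $n_i$ and $\mathbf t_i$ have been defined for all other $D_i$ appearing on $M$. Let $\Lambda=\sum(1-1/n_i)D_i$, the sum being over those divisors.

The boundary of the program on $M$ is dlt and is at least $E+\Lambda$. Slightly lower its coefficients along the exceptional divisors other than $E$. This gives a plt pair $(M,E+\Lambda')$, with $\Lambda'\geq\Lambda$, whose log canonical divisor is still negative on the contracted ray. By adjunction, a general fiber of the Stein factorization of the contraction of $E$ is a klt log Fano pair with boundary $\Diff_E(\Lambda')\geq\Diff_E(\Lambda)$.

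Outside a subset of codimension three, $M$ has quotient singularities~\cite[Proposition 9.3]{GKKP}. There it is the coarse space of a smooth stack with trivial stabilizers in codimension one. The pair $(M,E+\Lambda)$ is plt, and the nonzero coefficients of $\Lambda$ are at least $1/2$. Hence, at a codimension one point of $E$ on this stack, $E$ is smooth and meets at most one branch of $\Lambda$, transversally.

Take roots of order $n_i$ along the $D_i$. Over an open set containing a big open subset of $E$, we obtain a smooth stack $\cX$ with a smooth divisor $\cE$ lying over $E$. In codimension one, $\cE$ is the root stack of $E$ along prime divisors $G_l$ with orders $m_l$, and $\Diff_E(\Lambda)=\sum(1-1/m_l)G_l$.

By Lemma~\ref{lem:curves}(b), through a very general point of $\cE$ there is a map $C'=\PP^1\to\cE$ whose image in $M$ is a contracted curve. These maps form countably many families, so one family dominates $\cE$. For its general member, $T_\cE|_{C'}$ is generically generated by global sections, hence nef. The number $n=-\cE\cdot C'$ is a positive integer, and we assign it to $E$.

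Let $\cX_n$ be the $n$th root stack of $\cX$ along $\cE$, with root divisor $\cE_n$. Let $\gamma$ be the generic arc of type $nE$. It lifts to a map $C=\spec K[\![t]\!]\to\cX_n$ transverse to $\cE_n$. After extending $K$, a general member $C'$ passes through $\gamma(0)$. It lifts to $\cE_n$, with $\cE_n\cdot C'=-1$. The bundle $T_{\cX_n}|_{C'}$ is an extension of $\cO(-1)$ by a nef bundle, so its $H^1$ vanishes. Since $C$ is affine, $H^1(C\cup C',T_{\cX_n})=0$ as well.

The nodal curve $C\cup C'$ is the fiber $\{s=0\}$ of the blowup $S$ of $\spec K[\![s,t]\!]$ at its closed point. The map on this fiber extends to all thickenings, and by property 6 it extends to $S\to\cX_n$. Write the pullback of $\cE_n$ as $aC'+\Gamma$, with $\Gamma$ effective and not containing $C'$. We have $a\geq1$, and restriction to $C$ gives $a=1$. Restriction to $C'$ then gives $\Gamma\cdot C'=0$, so $\Gamma=0$.

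Because $C'$ is contracted in $V'$, we obtain a wedge in $V'$ with central arc $\gamma$, whose hits lift to $\cX\smallsetminus\cE$. By Lemma~\ref{lem:general} and induction, each hit splits into a concatenation of lists $\mathbf t_i$. Parts (c) and (b) of Lemma~\ref{lem:formal} now supply the list for $E$.

All the wedges used map to $V'$. If the central arc of such a wedge is centered on $H$, then so is one of its hits, since a multiple of $H$ is Cartier. The last assertion follows by the same induction.
\end{proof}

Two more lemmas are needed. The first puts two prescribed jets on one disc, while keeping all other bad points of the curve outside that disc.

\begin{lem}\label{lem:disc}
Let $G$ be a smooth projective variety, and let $G^\circ$ be an open subset containing a very free rational curve. Fix a nonempty affine open set $U\subseteq G^\circ$ and two jets $j_1,j_2\colon\spec\C[t]/(t^l)\to G$. Then there are a map $g\colon\PP^1_{\C(\!(s)\!)}\to G$ meeting $U$ and distinct $t_1,\dots,t_r\in s\C[\![s]\!]$ such that:
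\begin{enumerate}
\item $g(t_i+t)\equiv j_i$ modulo $t^l$ for $i=1,2$;
\item $g(t_i)\in G^\circ$ for $i\geq3$;
\item regular functions on $U$ pull back to $\C[\![s,t]\!][1/q]$, where $q=s\prod(t-t_i)$.
\end{enumerate}
\end{lem}

\begin{proof}
The tangent vectors of very free curves in $G^\circ$ fill a dense open subset of the tangent bundle of $G$. By property 5, there is a map $g_0\colon\PP^1\to G$ with jets $j_1,j_2$ at $0,1$ that sends $\infty$ to a general point. Let $J$ be the union of $\{0,1,\infty\}$ and $g_0^{-1}(G\smallsetminus G^\circ)$. Put $\Sigma=l'J$, where $l'$ exceeds both $l$ and the length of the scheme $g_0^{-1}(G\smallsetminus G^\circ)$.

Consider a family of maps with the same jets as $g_0$ along $\Sigma$. By Nakayama's lemma, the inverse image of $G\smallsetminus G^\circ$ is supported on $J$ in a neighborhood of $J$. So it is an open condition that this inverse image be contained in $J$.

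We claim that there is such a map $g_1$ which satisfies this condition and has $H^1(g_1^*T_G(-\Sigma))=0$. Choose general points $c_1,\dots,c_k$, so many that the bundle $\mathcal T=g_0^*T_G(\sum c_i-\Sigma)$ is globally generated. Blow up the points $(c_i,0)$ in $\PP^1\times\spec\C[\![s]\!]$. The special fiber of the resulting surface is $C_0+C'$, where $C'$ is the sum of the exceptional curves $C_i$. We extend $g_0$ from $C_0$ to this surface, keeping it constant in $s$ along $\Sigma$.

The extensions to $2C_0$ correspond to sections of $\mathcal T$. A general one induces a general tangent vector at each $g_0(c_i)$. Map $C_i$ to a very free curve in $G^\circ$ with that tangent vector. This defines the map on $2C_0+C'$. Now add $C_0$ and $C'$ alternately. The obstruction to passing from $(i+1)C_0+iC'$ to $(i+2)C_0+iC'$ lies in $H^1(\mathcal T)=0$. The obstruction to then adding $C'$ lies in $\bigoplus H^1(T_G|_{C_i}(-2))=0$. By property 6 the map extends to the surface.

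The bundle $T_G(C'-\Sigma)$ restricts to $\mathcal T$ on $C_0$ and to $T_G|_{C_i}(-1)$ on $C_i$, so it has no $H^1$ on the special fiber. The generic fiber therefore has both of the desired open properties. A map over $\C$ with these properties exists as well, which proves the claim.

Now let the point $1$ move to a point $b$, carrying its jet with it, and keep the other jets along $\Sigma$ fixed. By the vanishing of $H^1$, the scheme of such maps is smooth over the $b$-line at $g_1$. It remains an open condition that only the marked points map outside $G^\circ$. Hence a solution $g$ exists for $b=s$ over a finite extension of $\C(\!(s)\!)$.

Extract a root of $s$, and rename it $s$, so that $g$ and all points of $g^{-1}(G\smallsetminus U)$ are defined over $\C(\!(s)\!)$. Put $t_1=0$ and $t_2=b$, and let $t_3,\dots,t_r$ be the other such points of positive valuation. They map to $G^\circ$, because the remaining marked points are nonzero constants or $\infty$. If $t'$ has nonpositive valuation, then $t-t'$ is a unit of $\C[\![s,t]\!][1/s]$. This gives the third assertion.
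\end{proof}

The second lemma provides a Koll\'ar component along which the ambient variety is smooth in codimension two. This is our reason for multiplying by a line.

\begin{lem}\label{lem:component}
Let $(X,B)$ be an affine klt pair and $o\in X$ a closed point. Put $V=X\times\A^1$, and write $B$ also for $B\times\A^1$ and its strict transforms. There is a Koll\'ar component $F\subset V^+\to V$ over $(o,0)$ such that $F$ is of Fano type and both $F$ and $V^+$ are smooth along a big open subset of $F$.
\end{lem}

\begin{proof}
Take $E_0\subset X'$ as in property 3, and put $a=A_B(E_0)>0$. Let $\lambda$ be the coordinate on $\A^1$. Define a divisorial valuation on $V$ by
\[ \textstyle\sum f_i\lambda^i\longmapsto\min_i\,(\ord_{E_0}f_i+i). \]
Its log discrepancy is $a+1$. The Rees algebra of its valuation ideals is finitely generated, because that of $\ord_{E_0}$ is. Let $V^+$ be the $\proj$ of this algebra. The fiber over $(o,0)$ is the prime divisor $F=\proj R[\lambda]$, where $R$ is the associated graded ring of $\ord_{E_0}$, and $-F$ is relatively ample.

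Let $u$ be a divisorial valuation centered on $V$, and put $\alpha=u(E_0\times\A^1)$ and $\beta=u(\lambda)$. Then $u(F)=\min(\alpha,\beta)$. The log discrepancy of $u$ for $(V^+,B+F)$ is
\[ A_B(u)-(a+1)u(F)=A'(u)+a\alpha+\beta-(a+1)\min(\alpha,\beta), \]
where $A'$ is the log discrepancy for $X'\times\A^1$ with boundary $B+E_0\times\A^1+X'\times0$. Since $(X',E_0+B')$ is plt, $A'(u)\geq0$, with equality only if $u$ is monomial in the two divisors of coefficient one. The displayed number is therefore positive unless $u$ is a multiple of $\ord_F$. So $(V^+,B+F)$ is plt. By adjunction, $F$ is normal and of Fano type.

At a codimension one point of $F$, the degrees of the nonvanishing homogeneous elements of $R[\lambda]$ have greatest common divisor one. Indeed, either $\lambda$ is such an element, or the point is the prime $(\lambda)$ and all nonzero homogeneous elements of $R$ are. Hence $F$ is Cartier at this point. As $F$ is also regular there, so is $V^+$.
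\end{proof}

\begin{thm}\label{thm:add}
Let $(X,\Delta)$ be a pair over $\C$ with $X$ of klt type, and let $E_1,E_2$ be divisors over $X$ whose centers $Y,Z$ have a common point. Given finitely many nonzero regular functions $f$ on $X$, there are a divisor $E$ with center contained in $Y\cap Z$ and an integer $c\geq1$ such that
\[ cA_\Delta(E)\leq A_\Delta(E_1)+A_\Delta(E_2)\quad\text{and}\quad c\ord_Ef\geq\ord_{E_1}f+\ord_{E_2}f \]
for each of the given functions.
\end{thm}

\begin{proof}
Step 1. We fix the data. For a curve take $E=E_1=E_2$ and $c=2$, so assume $\dim X\geq2$. Choose a closed point $o\in Y\cap Z$. Shrink $X$ to an affine neighborhood on which $(X,B)$ is klt and both $K_X+B$ and $K_X+\Delta$ are $\R$-linearly trivial. Take $V$, $V^+$ and $F$ from Lemma~\ref{lem:component}, and pull $\Delta$ back to $V$.

We use the preceding constructions for the two divisors $\Delta$ and $B$. Put into $\cF$ the given functions, generators of the ideals of $Y$ and $Z$, and generators of an ideal $\mathfrak b$ with $\mathfrak b\cO_{V^+}=\cO(-m_0F)$ for some $m_0>0$. Choose $h$ and $\wt V$ so that $\wt V$ dominates $V^+$, and so that $F$ and the $E_i\times\A^1$ appear in $D$. Let $\wt F$ be the strict transform of $F$, and let $\tau_i$ be the type of contact one with $E_i\times\A^1$. Let $F^\circ\subseteq F$ be a big open subset along which $F$ and $V^+$ are smooth and over which $\wt F\to F$ is an isomorphism.

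Apply Proposition~\ref{prop:descent} to $(V,B)$, with $n_i=1$ for all divisors on $V$. Let $N\geq2$ be a common multiple of the resulting integers. Lemma~\ref{lem:general}, applied to root stacks of $\wt V$ and of $V^+$, gives two facts.
\begin{enumerate}
\item[(i)] An arc whose contact vector is divisible by $N$ splits into harmless types.
\item[(ii)] So does an arc of $V^+$ that is centered on $F^\circ$ and whose order along $F$ is divisible by $N$.
\end{enumerate}

Step 2. We show that, for $i=1,2$, some arc over $\C$ centered on $\wt F$ splits into $\tau_i$ and harmless types. Take $i=1$. Let $A^+$ denote log discrepancy for $(V^+,B+F)$, so that
\[ A^+(\gamma)=A_B(\gamma)-A_B(F)\ord_\gamma F. \]
We have $A^+(\wt F)=0$, and $A^+$ is positive on every other component of $D$. Thus there is a constant $c_0>0$ such that every arc satisfies
\begin{equation}\label{eq:plt}
\ord_\gamma F\leq m_{\wt F}(\gamma)+c_0A^+(\gamma).
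\end{equation}
Choose a multiple $N'$ of $N$ larger than $c_0A_B(E_1)$. Apply Proposition~\ref{prop:descent} to $(V^+,B+(1-1/N')F)$, assigning $N'$ to $F$ and $1$ to the other divisors on $V^+$. Call the resulting integers $n_j$.

The center of $E_1\times\A^1$ contains $(o,0)$. So this component of $D$ meets a component $D_j$ lying over $F$. At a general point of a component of their intersection, take coordinates in which the two divisors are $z_1=0$ and $z_2=0$. The wedge
\[ z_1=t-s,\qquad z_2=t^{n_j},\qquad z_3=\dots=z_d=0 \]
has two hits, of types $\tau_1$ and $n_jD_j$. Its central arc therefore splits into $\tau_1$, harmless types and copies of $N'\wt F$. By the last assertion of the proposition, at least one such copy occurs.

Apply Lemma~\ref{lem:krull}, taking $\tau_1$ and this copy as the first two types. Since $m_0\ord_\beta F$ is the least order of the chosen generators of $\mathfrak b$, the resulting arc $\beta$ satisfies
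\[ \ord_\beta F\geq\sum_{I}\ord_\tau F\geq N', \]
where $\tau$ runs over the types indexed by $I$. Subtracting $A_B(F)$ times the first inequality shows that the estimate of Lemma~\ref{lem:krull} holds for $A^+$ too. Harmless types have $A^+\leq1$, and $A^+(N'\wt F)=0$. Hence $A^+(\beta)\leq A^+(\tau_1)\leq A_B(E_1)$. By \eqref{eq:plt}, $m_{\wt F}(\beta)>0$, so $\beta$ is centered on $\wt F$. Finally, by (i) and Lemma~\ref{lem:formal}(b), each copy of $N'\wt F$ in its splitting can be replaced by harmless types.

Step 3. We enlarge the supply of such arcs. Let $\beta$ be as in Step 2, with center $p_i\in\wt F$. Choose coordinates $z_1,\dots,z_d$ at $p_i$ in which $D=\{z_1\cdots z_\nu=0\}$ and $\wt F=\{z_1=0\}$. Put $b_l=\ord z_l(\beta)\geq1$ for $l\leq\nu$. We claim that the following holds for large $M$.
\begin{enumerate}
\item[(iii)] If an arc $\gamma$ is centered at $p_i$, has $\ord z_l(\gamma)\geq M$ for all $l$, and has $\ord z_l(\gamma)\equiv b_l$ modulo $N$ for $l\leq\nu$, then it splits into $\tau_i$ and harmless types.
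\end{enumerate}
For $l\leq\nu$ write $z_l(\beta)=t^{b_l}\beta_l(t)^N$ and $z_l(\gamma)=t^{b_l}\gamma_l(t)^N$. Define a wedge with central arc $\gamma$ by
\[ z_l=t^{b_l}\bigl(\gamma_l(t)+s^{b_l}\beta_l(s^Nt)\bigr)^N\quad(l\leq\nu),\qquad
z_l=z_l(\gamma(t))+z_l(\beta(s^Nt))\quad(l>\nu). \]
Its hit at $t=0$ agrees with $\beta(s^Nt)$ to an order that tends to infinity with $M$. By Lemma~\ref{lem:formal}(a), for large $M$ this hit splits as $\beta$ does. Every other hit has contact vector divisible by $N$, so (i) applies to it. This proves (iii).

Step 4. We construct an arc that splits into $\tau_1$, $\tau_2$ and harmless types. Choose affine charts of $\wt V$ at $p_1$ and $p_2$ carrying the coordinates of Step 3. Choose also finitely many affine charts of $V^+$ that cover $F^\circ$ and on which $F$ is principal.

Let $U$ be an affine neighborhood of the generic point of $\wt F$ that lies in all these charts and meets no other component of $D$. After shrinking, $U\cap\wt F\subseteq F^\circ$, and $U$ has \'etale coordinates $y_1,\dots,y_d$ with $U\cap\wt F=\{y_1=0\}$. We may also assume that each chosen local equation of $F$ or $\wt F$ is $y_1$ times a unit of $U$.

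At $p_i$ take a long jet in $\wt F$ of the arc with $z_l=t^{b_l+NM}$ for $2\leq l\leq\nu$ and all other coordinates zero. By Lemma~\ref{lem:curves}(a), we may apply Lemma~\ref{lem:disc} to $\wt F$, $F^\circ$, $U\cap\wt F$ and these two jets. With $R=\C[\![s,t]\!]$, we obtain a homomorphism $g^*\colon\cO(U)\to R[1/q]$ that kills $y_1$.

We push this map off $\wt F$. Let $\partial=\partial/\partial y_1$, let $\delta=s^{a_0}\prod(t-t_j)^{a_j}$, and set
\[ \sigma^*f=\sum_{n\geq0}g^*(\partial^nf)\,\frac{\delta^n}{n!}\qquad(f\in\cO(U)). \]
As $\cO(U)$ is finitely generated, the pole order of $g^*(\partial^nf)$ along $q$ grows at most linearly in $n$. So for large $a_j$ the series converges $q$-adically and defines a homomorphism $\cO(U)\to R[1/q]$. By increasing the $a_j$, we can make it agree with $g^*$ modulo any prescribed $q^nR$ on any finite set of functions.

We have $\sigma^*y_1=\delta$, so $\sigma^*h$ is a unit of $R[1/q]$. Regular functions on $V$ are constant on $\wt F$. Hence $\sigma^*$ carries $\cO(V)$ into $R$, and we have a morphism $\sigma\colon\spec R\to V$.

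Consider the arc $\sigma(s,t_j+t)$. For large exponents it has the same center as $g(t_j+t)$, and agrees with it to high order in the appropriate chart. A local equation of $\wt F$ (for $j\leq2$) or of $F$ (for $j\geq3$) has order $a_j+a_j'$ along it, where $a'_j$ depends only on $g$ and the chart. We may therefore choose the residues of the $a_j$ modulo $N$ so that these arcs satisfy the hypotheses of (iii) for $j=1,2$, and those of (ii) for $j\geq3$.

The morphism $\sigma$ is not yet a wedge, because $h$ vanishes along $s=0$. Substitute $s=(t-s')^N$. Each $t-t_j$ becomes a unit times $t-t_j'$, where the $t'_j\in s'^2\C[\![s']\!]$ are distinct. Also $q$ does not vanish identically on $s'=0$. So we now have a wedge, with hits at the $t_j'$ and at $t=s'$.

The hit at $t_j'$ factors through the discrete valuation ring $R_{(t-t_j)}$ with ramification index one. It thus still satisfies the hypotheses of (iii) or (ii). The hit at $t=s'$ factors through $R_{(s)}$ with ramification index $N$, so (i) applies to it. By Lemma~\ref{lem:formal}(c), the central arc splits into $\tau_1$, $\tau_2$ and harmless types.

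Step 5. We conclude. Lemma~\ref{lem:krull} now gives an arc $\beta$ such that
\[ A_\Delta(\beta)\leq A_\Delta(E_1)+A_\Delta(E_2),\qquad \ord f(\beta)\geq\ord f(\tau_1)+\ord f(\tau_2)\quad(f\in\cF). \]
Let $u$ be the monomial valuation on $\wt V$, at the stratum containing $\beta(0)$, whose weights are the contact orders of $\beta$. It is an integral multiple of the valuation of a divisor. It has log discrepancy $A_\Delta(\beta)$ and takes the same values as $\beta$ on $\cF$. In particular it is positive on the ideals of $Y$ and $Z$.

The restriction of $u$ to $\C(X)$ is therefore nontrivial. By~\cite[Lemma 4.1]{BHJ} it equals $c\ord_E$ for a divisor $E$, and $c$ is a positive integer. The center of $E$ lies in $Y\cap Z$. Take a smooth model $X_1$ of $X$ containing $E$. The center of $u$ on $X_1\times\A^1$ lies over the generic point of $E$. So $A_\Delta(u)-cA_\Delta(E)$ is the log discrepancy of $u$ for $(X_1\times\A^1,E\times\A^1)$, which is nonnegative. This finishes the proof.
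\end{proof}

We can now answer Question~\ref{q:main}.

\begin{thm}\label{thm:sub}
Let $(X,\Delta)$ be a log canonical pair over $\C$ with $X$ of klt type. If $W$ is an irreducible component of the intersection of subvarieties $Y$ and $Z$, then $\mld(W)\leq\mld(Y)+\mld(Z)$.
\end{thm}

\begin{proof}
Take a log resolution on which the inverse image of $W$ is a divisor. Shrink $X$ around the generic point of $W$ so that $Y\cap Z=W$ and every component of this divisor dominates $W$. Choose $E_1$ and $E_2$ computing $\mld(Y)$ and $\mld(Z)$, and let $E$ and $c$ be given by Theorem~\ref{thm:add}.

On the resolution, the center of $E$ lies in a component $G$ of the inverse image of $W$. Since the pair is log canonical,
\[ \mld(W)\leq A_\Delta(G)\leq A_\Delta(E)\leq cA_\Delta(E)\leq\mld(Y)+\mld(Z).\qedhere \]
\end{proof}

Part (a) of the following corollary recovers, for varieties of klt type, the theorem of Landi mentioned in the introduction. Part (b) is the extension of Serre's theorem.

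\begin{cor}\label{cor:serre}
Let $(X,\Delta)$ be as in Theorem~\ref{thm:sub}.

\textup{(a)} For subvarieties $W\subseteq Y$ we have $\mld(W)\leq\mld(Y)+\dim Y-\dim W$ and $\mld(W)\leq\codim W$.

\textup{(b)} If $W$ is a component of $Y\cap Z$, then $\mld(W)\leq\codim Y+\codim Z$.
\end{cor}

\begin{proof}
If $W$ has codimension one in $Y$, it is a component of the intersection of $Y$ with a prime divisor. A prime divisor has $\mld\leq1$. Induction along a chain of subvarieties proves both inequalities in (a). Part (b) follows from (a) and the theorem.
\end{proof}

\begin{cor}\label{cor:powers}
Let $(R,\m)$ be the local ring of a closed point $o$ on a complex klt variety. Let $\p$ and $\q$ be nonzero primes with $\sqrt{\p+\q}=\m$ such that $R_\p$ and $R_\q$ are regular. Then $\Ht\p+\Ht\q\geq\mld(o)$. If equality holds, then each nonzero $f\in\p^{(m)}\cap\q^{(n)}$ has order at least $m+n$ along some divisor computing $\mld(o)$.
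\end{cor}

\begin{proof}
The order valuations of $R_\p$ and $R_\q$ have log discrepancies $\Ht\p$ and $\Ht\q$. Apply Theorem~\ref{thm:add} to them and to $f$, with $\Delta=0$, on a small neighborhood of $o$. The divisor $E$ has center $o$, so
\[ 0<\mld(o)\leq A_0(E)\leq cA_0(E)\leq\Ht\p+\Ht\q. \]
If the last number equals $\mld(o)$, then $c=1$ and $E$ computes $\mld(o)$.
\end{proof}

When $R$ is regular, $\mld(o)=\dim R$, and only the blowup of $o$ computes it. The conclusion is then $\p^{(m)}\cap\q^{(n)}\subseteq\m^{m+n}$, as in~\cite{SW}.

\section{Special Cases}\label{sec:special}

We look at three classes of varieties more closely. On affine space no rational curves are needed, and one valuation works for all functions at once.

\begin{prop}\label{prop:affine}
Let $E_1$ and $E_2$ be divisors over $\A^d$ whose centers contain a point $o$. Then there are a divisor $E$ whose center contains $o$ and an integer $c\geq1$ such that $cA_0(E)\leq A_0(E_1)+A_0(E_2)$ and $c\ord_Ef\geq\ord_{E_1}f+\ord_{E_2}f$ for every polynomial $f$.
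\end{prop}

\begin{proof}
Let $Z_i$ be the closure of the set of arcs of $\A^d$ that are transverse to $E_i$ on a resolution. By~\cite{ELM}, it is an irreducible cylinder of codimension $A_0(E_i)$ whose generic arc defines $\ord_{E_i}$. It is closed and stable under scaling of $t$, so it contains the constant arc at $o$.

It follows that the constant map lies in $\cZ$ over every $(t_1,t_2)$. So $Z_1*Z_2$ has a component $C$ through the constant arc. Since $\cZ$ is irreducible and translation invariant, and $t_1=t_2$ is one equation, $\codim C=A_0(E_1)+A_0(E_2)$. Every $f$ has order at least $\ord_{E_1}f+\ord_{E_2}f$ on $C$. By~\cite{ELM} again, the generic arc of $C$ defines a valuation $c\ord_E$ with $cA_0(E)\leq\codim C$, and its center contains $o$.
\end{proof}

For cones, the local theorem becomes a global one.

\begin{prop}\label{prop:fano}
Let $M$ be a complex Fano manifold with $-K_M\sim rH$ for an ample divisor $H$. If $Y$ and $Z$ are subvarieties with $\codim Y+\codim Z<r$, then $Y\cap Z\neq\emptyset$.
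\end{prop}

\begin{proof}
The cone $X=\spec\bigoplus_{n\geq0}H^0(M,nH)$ is resolved by the total space of $\cO_M(-H)$. The zero section has log discrepancy $r$. Hence $X$ is klt, and its vertex has minimal log discrepancy $r$. If $Y$ and $Z$ were disjoint, their cones would meet only at the vertex, contradicting Corollary~\ref{cor:serre}(b).
\end{proof}

The bound is sharp for projective spaces. It is also sharp for a quadric of dimension $2m\geq2$, which has index $2m$ and contains two disjoint linear spaces of dimension $m$.

Finally, we show that the klt hypothesis cannot be dropped. Quotients of non-klt singularities were used by Nakamura and Shibata~\cite{NS} to disprove precise inversion of adjunction, and our example is in the same spirit.

\begin{ex}\label{ex:lc}
Let $C$ be an elliptic curve with a nonzero $2$-torsion point $\eta$. The involutions $g_1(a)=-a$ and $g_2(a)=-a+\eta$ generate a group $G\cong(\mathbb Z/2)^2$. Each of them has fixed points, but $g_1g_2$ has none. Let $L$ be the pullback of $\cO(1)$ from $C/G\cong\PP^1$, and let $\widehat C$ be the cone over $(C,L)$, with vertex $0$. Let $G$ act on $\widehat C\times\A^2\times\A^2$ by
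\[ g_1(a,u,w)=(g_1a,-u,w),\qquad g_2(a,u,w)=(g_2a,u,-w). \]
The action is free in codimension one, so the quotient $X$ is log canonical. Let $Y$ and $Z$ be the images of $0\times0\times\A^2$ and $0\times\A^2\times0$. They meet in a single point $o$.

Let $T$ be the product of the total space of $L^{-1}$ with $\A^4$, and let $S\subset T$ be the zero section times $\A^4$. The map from $(T,S)$ to $X$ is crepant. Near a fixed point of $g_1$ on $C$, take a coordinate $\alpha$ with $g_1^*\alpha=-\alpha$ and an invariant equation $\xi$ of $S$. Give $(\alpha,u_1,u_2,\xi)$ the weights $(\frac12,\frac12,\frac12,1)$. This defines the valuation of a divisor over $X$ with center $Y$ and log discrepancy $3/2$. Hence $\mld(Y)\leq3/2$, and likewise $\mld(Z)\leq3/2$.

Now let $E$ have center $o$, and extend $\ord_E$ to a valuation $v$ on $T$. The inertia group of $v$ is cyclic and fixes the center of $v$ pointwise. If it is trivial, $v$ is integer valued, and
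\[ A_0(E)\geq v(u_1)+v(u_2)+v(w_1)+v(w_2)\geq4. \]
Otherwise it is generated by $g_1$ or by $g_2$, say by $g_1$. Then the center lies over a fixed point of $g_1$ on $C$, and $v$ is at least $1/2$ on $\alpha$, $u_1$ and $u_2$. The functions $w_1$ and $w_2$ are invariant under the inertia group, so their values are positive integers. Thus $A_0(E)\geq3/2+2$. We conclude that
\[ \mld(o)\geq\tfrac72>3\geq\mld(Y)+\mld(Z). \]
\end{ex}

\end{document}
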